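\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Pj}{\mathbb{P}}
\newcommand{\Calo}{\mathcal{O}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\dd}{\mathfrak{d}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[The Poincar\'e problem for integrable maps]{The Poincar\'e problem for integrable birational maps in dimension three}
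\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the Poincar\'e problem for the non-linearisable integrable birational maps of the complex projective 3-space. Suppose that a map of degree $d$ and infinite order has two invariants whose general level set is an irreducible curve of genus one. We prove that this curve has degree at most $d^{\kappa}$, where $\kappa$ is an effectively computable absolute constant. It follows that such maps form finitely many algebraic families in each degree. It also follows that one can decide whether a map defined over $\overline{\Q}$ is algebraically integrable with quadratic degree growth, and compute its invariants. In every dimension, we prove a similar bound unless the space is covered by rational curves whose iterates have bounded degree.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

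\section{Introduction}
\label{sec:intro}

The subject of this paper is the relation between the degree of an integrable birational transformation of $\Pj^3$ and the degree of its invariants. We show that, for maps with quadratic growth, the first controls the second. In this way the search for invariants becomes a finite computation.

Our starting point is the work of Graffeo and Gubbiotti \cite{GG}. They consider a finite family of maps of $\Pj^3$ modelled on the Kahan--Hirota--Kimura (KHK) discretisation of the Euler top \cite{HK}. They single out the members with quadratic growth, and find two invariants for each of them from a special configuration of points. For an arbitrary map no such configuration is at hand. The standard methods then look for invariants one degree at a time \cite{FV,CEM}, and it is not known when to stop. This drawback is pointed out in the appendix of \cite{GLT}. It is the discrete form of a problem of Poincar\'e \cite{Poi}, who asked for a bound on the degree of the general solution of an algebraically integrable differential equation.

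To state our answer we need some terminology.

\begin{definition}
Let $\Phi\in\Bir(\Pj^M)$. Its \emph{degree} $d$ is the common degree of coprime homogeneous polynomials defining it, and $d_n\le d^n$ is the degree of $\Phi^n$. An \emph{invariant} is a rational function $R$ with $R\circ\Phi=R$. The map is \emph{algebraically integrable} if it has $M-1$ functionally independent invariants.
\end{definition}

\begin{remark}
\label{rem:genus}
Let $\Phi$ be algebraically integrable of infinite order. Some iterate of $\Phi$ preserves each component of the general level set of the invariants. These components are curves with infinitely many automorphisms, so there are two cases.
\begin{itemize}
\item They are rational. The iterate acts on them by M\"obius transformations, and $d_n=O(n)$. Such maps are linearisable or have bounded degrees.
\item They have genus one. The iterate acts on them by translations, and $d_n$ grows quadratically (see \cite{Bel} and Remark \ref{rem:quadratic}).
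\end{itemize}
\end{remark}

\begin{definition}
\label{def:elliptic}
A map $\Phi\in\Bir(\Pj^M)$ is an \emph{elliptic translation} if it has infinite order and preserves each fibre of a dominant rational map $\Pj^M\dashrightarrow B$ whose general fibre is an irreducible curve of geometric genus one. We denote by $N(\Phi)$ the degree in $\Pj^M$ of this general \emph{invariant curve}.
\end{definition}

Thus a map is algebraically integrable with quadratic growth exactly when one of its iterates is an elliptic translation. The following theorem is our main result. Its proof occupies Sections \ref{sec:curve} and \ref{sec:degree}.

\begin{theorem}
\label{thm:main}
Let $\Phi\in\Bir(\Pj^M)$ be an elliptic translation of degree $d$.
\begin{enumerate}
\item If $M=3$, then $N(\Phi)\le d^{\kappa}$, where $\kappa$ is an effectively computable absolute constant.
\item For every $M\ge2$ there is an effectively computable integer $n_M$, depending only on $M$, such that at least one of the following holds:
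\begin{itemize}
\item $N(\Phi)\le d_{n_M}$;
\item through a very general point of $\Pj^M$ passes a rational curve $\Gamma$ such that the degrees of the curves $\Phi^n(\Gamma)$ are bounded.
\end{itemize}
\end{enumerate}
\end{theorem}

We assume nothing on singularity confinement, on spaces of initial values or on preserved measures. In Section \ref{sec:invariants} we draw the following consequences.

\begin{corollary}
\label{cor:main}
In dimension three the following statements hold.
\begin{enumerate}
\item The field of invariants of an elliptic translation of degree $d$ is generated by functions whose degree is bounded by a computable function of $d$.
\item The elliptic translations of degree $d$ form a constructible subset of the space of quadruples of forms of degree $d$.
\item There is an algorithm which, given $\Phi\in\Bir(\Pj^3)$ with algebraic coefficients, decides whether $\Phi$ is algebraically integrable with quadratic degree growth. If it is, the algorithm returns two independent invariants.
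\end{enumerate}
\end{corollary}

\begin{remark}
Let us compare these statements with earlier work.
\begin{itemize}
\item For differential equations the analogue of Theorem \ref{thm:main} fails already in the plane. Lins Neto \cite{LN} found foliations of fixed degree whose general leaves are curves of genus one and of arbitrarily large degree. An algorithm for first integrals of plane foliations appeared only recently \cite{PP}.
\item In $\Pj^2$, elliptic translations are the Halphen twists \cite{Giz,DF}. There the degree of the pencil is controlled by the action on the Picard lattice of a surface; see Cantat, D\'eserti and Xie \cite{CDX}. That argument uses the intersection form, and does not carry over to $\Pj^3$.
\item In every dimension, Hu \cite{Hu} proved that zero algebraic entropy forces polynomial degree growth. That theorem does not concern invariants, and we do not use it.
\end{itemize}
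\end{remark}

The idea of the proof is to build a pluricanonical form on $\Pj^M$ with two properties. Its main poles lie on a hyperplane and on one of its preimages, with weight proportional to $1/N(\Phi)$. It also vanishes on the large hypersurface where the translation has finite order. Since a form on $\Pj^M$ has more poles than zeros, $N(\Phi)$ cannot be large. The size of the hypersurface is guaranteed by the height bound of Hindry and Silverman \cite{HS}. When the construction fails in dimension three, the map preserves a conic bundle, and we use the method of Sarkisov \cite{Sar,Cor}. Adjoint linear systems were applied to the Poincar\'e problem for foliations by Pereira and Svaldi \cite{PS}.

The paper is organised as follows. \textsc{Section \ref{sec:examples}} recalls the Euler top and shows that the hypotheses of Theorem \ref{thm:main} cannot be dropped. \textsc{Section \ref{sec:curve}} attaches a pointed elliptic curve to an elliptic translation, and divides these maps into two types, \textit{(A)} and \textit{(B)}. \textsc{Section \ref{sec:degree}} bounds $N(\Phi)$ for each type. \textsc{Section \ref{sec:invariants}} constructs the invariants, and \textsc{Section \ref{sec:concl}} lists what remains open.

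\section{The Euler top and two counterexamples}
\label{sec:examples}

By \cite[Section 2]{GG}, the KHK discretisation of the Euler top is projectively equivalent to $g_0\circ c_3$. Here $c_3$ is the standard Cremona transformation of $\Pj^3$, and $g_0$ has matrix $2I-J$, where $J$ is the $4\times4$ matrix of ones. This map has $d_n=2n^2+1$. The ratios of the quadrics
\[
x_1x_2+x_3x_4,\qquad x_1x_3+x_2x_4,\qquad x_1x_4+x_2x_3
\]
are invariants, so it is an elliptic translation with $d=3$ and $N=4$. The other integrable maps with quadratic growth in \cite{GG} permute quartic curves of this kind, and have an iterate which is an elliptic translation.

Two elementary families, written in affine coordinates, explain the hypotheses in Definition \ref{def:elliptic}.

\begin{remark}
For $r\ge1$, the quadratic map $(x,y,z)\mapsto(x+1,\,y(x+r)/x,\,z)$ has the invariants
\[
z,\qquad \frac{y}{x(x+1)\cdots(x+r-1)}.
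\]
Its invariant curves are rational of degree $r$. So no bound in terms of $d$ exists in genus zero.
\end{remark}

\begin{remark}
Let $\Psi$ be an elliptic translation of the plane and let $\zeta$ be a primitive $r$-th root of unity. The map $(x,y,z)\mapsto(\Psi(x,y),\zeta z)$ has degree independent of $r$. The closure of a general orbit is a union of $r$ curves of genus one. So irreducibility is needed for a uniform bound. For the algorithm we get around this by passing to a computable iterate (Lemma \ref{lem:iterate}).
\end{remark}

\section{The elliptic curve of an integrable map}
\label{sec:curve}

In this section and in the next one, $\Phi\in\Bir(\Pj^M)$ is an elliptic translation and $N=N(\Phi)$. Note that $d\ge2$, because a projectivity of infinite order has no general orbit dense in a curve of genus one.

\begin{notation}
Put $\K=\C(\Pj^M)$, and let $\K_0=\C(B)$ be the field of invariants. It is algebraically closed in $\K$, and $\K=\K_0(C)$ for a smooth projective curve $C$ of genus one over $\K_0$. This curve is a torsor under its Jacobian
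\[
E\colon\ y^2=x^3+ax+b,\qquad a,b\in\K_0.
\]
The map $\Phi$ acts on $C$ as the translation by a non-torsion point $P=(x_P,y_P)\in E(\K_0)$.

A divisorial valuation of $\K$ is \emph{horizontal} if it is trivial on $\K_0$, and \emph{vertical} otherwise. The horizontal ones are the closed points of $C$. We fix a very general hyperplane $H=H_0$, and put $H_n=\Phi^{-n}(H)$. This is an irreducible hypersurface of degree $d_n$. On $C$ it is a divisor of degree $N$, the translate of $H$ by $-nP$.
\end{notation}

\subsection{Heights}

Let $V\subset\Pj^M$ be a prime divisor, with valuation $v$. For a nonzero $Q\in E(\K_0)$ define
\begin{gather*}
w_V=\min\{\lfloor v(a)/4\rfloor,\lfloor v(b)/6\rfloor\},\qquad
\dd_V=v(4a^3+27b^2)-12w_V\ge0,\\
\iota_V(Q)=\max\{0,\,w_V-v(x(Q))/2\}.
\end{gather*}
All three numbers vanish if $V$ is horizontal. Put
\[
\chi=-\sum_Vw_V\deg V,\qquad \iota(Q)=\sum_V\iota_V(Q)\deg V.
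\]
Then $\sum_V\dd_V\deg V=12\chi$.

\begin{lemma}
\label{lem:nonconstant}
The curve $E$ is not defined over $\C$, and $\chi\ge1$.
\end{lemma}

\begin{proof}
The rule $q\mapsto[Nq-H]$ is a non-constant morphism $C\to E$ over $\K_0$. If $E$ were defined over $\C$, we would get a non-constant rational map from $\Pj^M$ to a complex elliptic curve, which is absurd.

If $\chi=0$, then $\sum w_VV$ is the divisor of some $f\in\K$. The functions $a/f^4$ and $b/f^6$ have no poles, so they are constant. Then $f$ is algebraic over $\K_0$, so $f\in\K_0$ and $E$ is defined over $\C$.
\end{proof}

We use two results on an elliptic surface with section over $\Pj^1$, of arithmetic genus $\chi\ge1$. Let $\langle\cdot,\cdot\rangle$ be its height pairing and $O$ its zero section.
\begin{itemize}
\item By Shioda's formula \cite{Shi}, every section $Q\neq O$ satisfies
$\langle Q,Q\rangle=2\chi+2(Q\cdot O)-\mathrm{contr}(Q)$. Each singular fibre contributes to $\mathrm{contr}(Q)$ a non-negative amount, at most a quarter of the order of the discriminant. So $0\le\mathrm{contr}(Q)\le3\chi$.
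\item By Hindry and Silverman \cite[Theorem 0.2]{HS}, there is an explicit absolute constant $c_0>0$ such that every non-torsion section satisfies
\begin{equation}
\label{eq:HS}
\tfrac12\langle Q,Q\rangle\ge c_0\chi.
\end{equation}
\end{itemize}

Restrict $E$ and $P$ to a very general line of $\Pj^M$. We obtain such a surface, with the same $\chi$ and with $(nP\cdot O)=\iota(nP)$. Writing $\hh=\frac12\langle P,P\rangle$, we get
\begin{equation}
\label{eq:heights}
\iota(nP)\ge n^2\hh-\chi,\qquad \iota(P)\le\hh+\tfrac12\chi,\qquad \hh\ge c_0\chi.
\end{equation}

\begin{remark}
\label{rem:quadratic}
The number $d_n$ is the Weil height of the $n$-th iterate of the generic point of the line. By the theory of N\'eron and Tate, $d_n=N\hh n^2+O(n)$, and $\hh>0$. The implied constant depends on the unknown fibration, so this formula gives no bound for $N$.
\end{remark}

\subsection{The two types}

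Since $P$ is not torsion, $y_P\ne0$. Consider the invariants
\[
u_1=x_P^3/y_P^2,\qquad u_2=a^3/y_P^4.
\]
They do not depend on the Weierstrass equation. In a global minimal equation on $\Pj^M$, the coefficient $a$ is a form of degree $4\chi$. Moreover $x_P=X/Z^2$ and $y_P=Y/Z^3$, for forms $X,Y,Z$ of degrees $2(\chi+\iota(P))$, $3(\chi+\iota(P))$ and $\iota(P)$. With \eqref{eq:heights} this gives
\begin{equation}
\label{eq:degu}
\deg u_1+\deg u_2\le18(\chi+\iota(P))\le18\hh+27\chi.
\end{equation}

Let $\K_1\subset\K_0$ be the algebraic closure of $\C(u_1,u_2)$ in $\K$. If $x_P\neq0$, rescale the equation so that $x_P=y_P$. If $x_P=0$, then $a\neq0$ because $3P\ne O$, and we rescale so that $a=y_P$. In both cases $x_P,y_P,a,b$ lie in $\K_1$. So $E$ and $P$ are defined over $\K_1$. By Lemma \ref{lem:nonconstant}, $\K_1$ has transcendence degree one or two.

Let $Y$ be the geometric generic fibre of the fibration defined by $\K_1\subset\K$. We take a smooth projective model on which the map to $\Pj^M$ is a morphism, and call $L$ the pull-back of the hyperplane class.

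\begin{definition}
The map $\Phi$ is of type \textit{(A)} if $K_Y+\frac1{2N}L$ is pseudo-effective, and of type \textit{(B)} otherwise.
\end{definition}

If $\K_1=\K_0$, then $Y$ is a curve of genus one and $\Phi$ is of type \textit{(A)}. This always happens for $M=2$.

\begin{lemma}
\label{lem:typeB}
If $\Phi$ is of type \textit{(B)}, then $Y$ is uniruled. Moreover, through a very general point of $\Pj^M$ passes a rational curve whose iterates have bounded degree.
\end{lemma}

\begin{proof}
As $L$ is nef, $K_Y$ is not pseudo-effective, so $Y$ is uniruled \cite{BDPP}. On a very general fibre of the fibration, $E$ is a fixed complex elliptic curve which acts birationally, and $\Phi$ acts as one of its points. So the iterates of a very general rational curve in that fibre belong to the algebraic family of its translates.
\end{proof}

\section{The degree of the invariant curves}
\label{sec:degree}

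We treat the two types separately. Type \textit{(A)} is handled in every dimension, and type \textit{(B)} in dimension three.

\subsection{Case \textit{(A)}}

For a divisorial valuation $v$ of $\K$, put
\[
\alpha(v)=2M\bigl(\max\{0,-v(u_1)\}+\max\{0,-v(u_2)\}\bigr).
\]
It vanishes if $v$ is horizontal.

\begin{lemma}
\label{lem:form}
Let $\Phi$ be of type \textit{(A)}. There are a positive multiple $m$ of $2N$ and a nonzero rational $m$-canonical form $\sigma$ such that $\ord_H\sigma\ge-m/N$, and $\ord_v\sigma\ge-m\,\alpha(v)$ for every other divisorial valuation $v$.
\end{lemma}

\begin{proof}
Let $X\to\Pj^M$ be a smooth model on which $u=(u_1,u_2)$ is a morphism to $\Pj^1\times\Pj^1$. The pull-back of $H$ to $X$ is smooth and irreducible. Let $G$ be the sum of the polar divisors of $u_1$ and $u_2$.

We claim that $K_X+\frac1{2N}H+2MG$ is pseudo-effective. Suppose that it is not. Replace $2MG$ by a general $\Q$-linearly equivalent boundary, so that the pair is klt. By \cite[Corollary 1.3.3]{BCHM}, a minimal model program for this pair ends with a Mori fibre space. Each contracted ray is spanned by a curve on which $-(K+\frac1{2N}H)$ has degree at most $2M$ \cite{Kaw}. Since $G$ is nef and Cartier, the ray is $G$-trivial. So, by induction, every step takes place over $\Pj^1\times\Pj^1$. The final fibration then gives a covering family of curves contracted by $u$, on which $K_X+\frac1{2N}H$ is negative. This contradicts type \textit{(A)}.

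Since $H$ is big, $K_X+\frac1NH+2MG$ is big. A nonzero section of a multiple is a form $\sigma$ with the required orders along the prime divisors of $X$. The inequality also holds for the exceptional valuations, because the pair $(X,\frac1NH)$ is canonical.
\end{proof}

Fix $n\ge1$ and put $\sigma_n=(\Phi^n)^*\sigma$. As $u_1$ and $u_2$ are invariants, $\sigma_n$ satisfies Lemma \ref{lem:form} with $H_n$ in place of $H$. We now move its pole by the theorem of the square. Define $\phi\in\K=\K_0(C)$ by
\[
\phi(q)=\prod_{z\in H_n}\bigl(x(q-z)-x(nP)\bigr),
\]
where $z$ runs over the $N$ geometric points of $H_n$ on $C$. The divisor of $\phi$ on $C$ is $H_0+H_{2n}-2H_n$. Put
\[
\sigma'=\phi^{-m/2N}\sigma_n.
\]

Let $\eta$ be a nonzero top-degree form of $\K_0$, and let $\omega$ be the differential on $C$ corresponding to $dx/y$. The form $\eta\wedge\omega$ has order zero at every horizontal valuation. Write $\sigma_n=g\,(\eta\wedge\omega)^m$ and $\sigma'=g'(\eta\wedge\omega)^m$. Then, on $C$,
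\begin{equation}
\label{eq:horizontal}
\operatorname{div}(g')\ge-\frac m{2N}(H_0+H_{2n}).
\end{equation}
In particular, $g'$ has at most $m$ poles on $C$. This is what allows the following estimate.

\begin{lemma}
\label{lem:local}
For every vertical prime divisor $V\subset\Pj^M$, with valuation $v$,
\[
\ord_V\sigma'\ge m\bigl(\iota_V(nP)-w_V-\tfrac14\dd_V-\alpha(v)\bigr).
\]
\end{lemma}

\begin{proof}
Let $\varpi$ be a uniformiser of $\Calo_V$, and write $w=w_V$ and $o=\ord_V(\eta\wedge\omega)$. The coordinates $x_V=\varpi^{-2w}x$ and $y_V=\varpi^{-3w}y$ define a Weierstrass model over $\Spec\Calo_V$. Let $W$ be its smooth locus, and $\xi$ the valuation of $\K(E)$ given by the special fibre of $W$. The relative differentials of $W$ are generated by $\varpi^w\,dx/y$.

Let $p\in C(\K)$ be the generic point, and let $\mu\colon E_\K\to C$ be the map $\varepsilon\mapsto p+\varepsilon$. For $f\in\K$, the function $\mu^*f$ takes the value $f$ at the origin. We write $\xi(f)$ for $\xi(\mu^*f)$. On $\K_0$ the valuations $\xi$ and $v$ agree.

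\smallskip\noindent\emph{Step 1: the vector field along the curves.}
Let $\partial$ be the $\K_0$-derivation of $\K$ dual to $\omega$. Write $\partial=\varpi^{w-r}\partial_0$, where $r\in\Z$ and the vector field $\partial_0$ is regular and nonzero at the generic point of $V$. Put $r^+=\max\{r,0\}$. Contracting $\eta\wedge\omega$ with $\partial$ gives $\pm\eta$. So, as an $(M-1)$-form on $\Pj^M$, $\eta$ has order $o+w-r$ along $V$.

Since $V$ is vertical, $\partial_0$ kills a function of nonzero valuation. Hence $\partial_0\varpi\in\varpi\Calo_V$, and
\begin{equation}
\label{eq:derivation}
v(\partial f)\ge v(f)+w-r\qquad\text{for all } f\in\K.
\end{equation}

\smallskip\noindent\emph{Step 2: a lower bound for $\xi(g)$.}
Regard $W$ as a localisation of a smooth complex variety of dimension $M+1$. The $M$-form
\[
\mu^*(\eta\wedge\omega)=\eta\wedge\omega+\eta\wedge dx/y
\]
is regular on the generic fibre of $W$. Let $o'$ be its order along the special fibre. Its restriction to the zero section is $\eta\wedge\omega$, so $o'\le o$. Its image in the quotient $\Omega^{M-1}_{\Pj^M}\otimes\Omega^1_{W/\Calo_V}$ is $\eta\otimes dx/y$, so $o'\le(o+w-r)-w$. Thus $o'\le o-r^+$.

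The restriction of $\xi$ to $\K$ is non-trivial, so it is a multiple of a divisorial valuation $v_1$, which is vertical. Let $f_0\in\K_0$ be the product of the $u_i^{-2M}$ with $v(u_i)<0$. By Lemma \ref{lem:form}, the form $f_0^m\sigma_n$ is regular at $v_1$. Its pull-back by $\mu$ is therefore regular along the special fibre of $W$. This reads $m\alpha(v)+\xi(g)+mo'\ge0$. Hence
\begin{equation}
\label{eq:step2}
\xi(g)\ge-m\bigl(o-r^++\alpha(v)\bigr).
\end{equation}

\smallskip\noindent\emph{Step 3: from $\xi$ back to $v$.}
Let $\theta$ be the formal logarithm of $W$ for the differential $\varpi^w\,dx/y$. The residue characteristic is zero, so $\theta$ is a coordinate on the residue disc of the origin. Taylor's formula gives
\[
\mu^*g'=\sum_{j\ge0}\frac{\partial^jg'}{j!}\,\varpi^{-wj}\theta^j.
\]
By \eqref{eq:derivation}, the $j$-th coefficient has valuation at least $v(g')-jr$. So $\mu^*g'$ has no pole with $v(\theta)>r^+$.

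By Weierstrass preparation in $\widehat{\Calo}_V[[\theta]]$, we can write
\[
\mu^*g'=\varpi^{\xi(g')}\cdot(\text{unit})\cdot A_1(\theta)/A_2(\theta),
\]
with $A_1$ and $A_2$ coprime distinguished polynomials. The roots of $A_2$ are poles of $\mu^*g'$. By \eqref{eq:horizontal} there are at most $m$ of them, and each has valuation at most $r^+$. Setting $\theta=0$, we get
\begin{equation}
\label{eq:step3}
v(g')\ge\xi(g')-mr^+.
\end{equation}

\smallskip\noindent\emph{Step 4: an upper bound for $\xi(\phi)$.}
Extend $v$ to $\overline\K$, and $\xi$ to the corresponding Gauss valuation of $\overline\K(E)$. Let $a_V,b_V$ be the coefficients of the model $W$. For $Q\in E(\overline\K)$, put $\tilde x=x_V(\varepsilon+Q)$ and $\tilde y=y_V(\varepsilon+Q)$.

The invariant derivation $\partial_W$ with $\partial_Wx_V=y_V$ preserves the coordinate ring of the model, so it does not decrease $\xi$. It commutes with translations, so $\partial_W\tilde x=\tilde y$ and $2\partial_W\tilde y=3\tilde x^2+a_V$. If $\xi(\tilde x)<0$, the Weierstrass equation gives $\xi(\tilde y)=\frac32\xi(\tilde x)<\xi(\tilde x)$, which is impossible. So $\xi(\tilde x)\ge0$.

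If $\iota_V(nP)>0$, it follows that $\xi(\tilde x-x_V(nP))=-2\iota_V(nP)$. In any case,
\[
\xi(\tilde x-x_V(nP))\le\xi(\tilde y)\le\xi(3\tilde x^2+a_V).
\]
The identity
\[
4a_V^3+27b_V^2=(3\tilde x^2+4a_V)(3\tilde x^2+a_V)^2-27(\tilde x^3+a_V\tilde x-b_V)\,\tilde y^2
\]
then shows that $2\xi(\tilde y)\le\dd_V$. So in both cases $\xi(\tilde x-x_V(nP))\le\frac12\dd_V-2\iota_V(nP)$. Taking $Q=p-z$ and multiplying over $z\in H_n$, we find
\begin{equation}
\label{eq:step4}
\xi(\phi)\le N\bigl(2w+\tfrac12\dd_V-2\iota_V(nP)\bigr).
\end{equation}

\smallskip
Finally, by \eqref{eq:step3} and \eqref{eq:step2},
\[
\ord_V\sigma'=v(g')+mo\ge\xi(g)-\tfrac m{2N}\xi(\phi)+m(o-r^+)\ge-m\alpha(v)-\tfrac m{2N}\xi(\phi).
\]
The lemma follows from \eqref{eq:step4}.
\end{proof}

We can now prove the bound for maps of type \textit{(A)}.

\begin{proposition}
\label{prop:caseA}
Let $\Phi\in\Bir(\Pj^M)$ be of type \textit{(A)}. For every $n\ge1$,
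\begin{equation}
\label{eq:caseA}
\frac{1+d_{2n}}{2N}\ \ge\ M+1+(n^2-36M)\,\hh-(54M+3)\,\chi.
\end{equation}
In particular, $N\le d_{2n}$ as soon as $n^2\ge36M+(54M+3)/c_0$.
\end{proposition}

\begin{proof}
The divisor of $\sigma'$ on $\Pj^M$ has degree $-m(M+1)$. We estimate its horizontal part by \eqref{eq:horizontal} and its vertical part by Lemma \ref{lem:local}. After dividing by $m$, we get
\[
-(M+1)\ge-\frac{1+d_{2n}}{2N}+\iota(nP)+\chi-3\chi-2M(\deg u_1+\deg u_2).
\]
Inequality \eqref{eq:caseA} follows from \eqref{eq:heights} and \eqref{eq:degu}. The last assertion uses $\hh\ge c_0\chi$.
\end{proof}

Together with Lemma \ref{lem:typeB}, this proves part (2) of Theorem \ref{thm:main}.

\subsection{Case \textit{(B)}}

Let $M=3$ and let $\Phi$ be of type \textit{(B)}. Then $\K_1\ne\K_0$, so $\K_1=\C(t)$ by L\"uroth's theorem, and $Y$ is a ruled surface. Let $e$ be the degree of the invariant $t$.

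The map $q\mapsto[Nq-H]$ defines a rational map from $Y$ to $E$ over $\K_1$. Its Stein factorisation is the ruling $Y\to F$. The curve $F$ is defined over $\K_1$. It has genus one, since it covers $E$ and is covered by $C$. Let $\Gamma$ be a general fibre of the ruling, and put
\[
\gamma=L\cdot\Gamma,\qquad k=\deg(C\to F).
\]
The class $K_Y+\frac1{2N}L$ is not pseudo-effective, so it is negative on a covering family of rational curves. These can only be the curves $\Gamma$. Hence
\begin{equation}
\label{eq:gammaN}
\gamma<4N.
\end{equation}

The cover $C\to F$ induces an isogeny $\psi$ of degree $k$ from $E$ to the Jacobian of $F$. It is defined over $\K_1$, because $\K_1$ is algebraically closed in $\K_0$. The map $\Phi$ acts on $F$ as the translation $\tau$ by $\psi(P)$.

Let $S\to\Pj^1$ be the relatively minimal elliptic surface with generic fibre $F$, and let $\rho\colon\Pj^3\dashrightarrow S$ be the induced map. We also write $F$ for the class of a fibre. The surface $S$ is unirational, hence rational. So $K_S\equiv-F/\nu$ for an integer $\nu\ge1$, and each fibre has at most nine components. The translation $\tau$ is an automorphism of $S$.

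From now on we replace $\Phi$ by $\Phi^{2520}$, so that $\tau$ preserves every component of every fibre. This leaves $N$ unchanged, and replaces $d$ by at most $d^{2520}$.

\begin{lemma}
\label{lem:eichler}
There is a number $\beta\ge2c_0k$ such that, for every divisor $D$ on $S$ and every $j\in\Z$,
\[
(\tau^{j+1})^*D-2(\tau^j)^*D+(\tau^{j-1})^*D\equiv\beta\,(D\cdot F)\,F.
\]
\end{lemma}

\begin{proof}
The map $\tau^*$ fixes the vertical classes and acts trivially on $\mathrm{Pic}^0$ of the generic fibre. So it is unipotent on the negative definite space $F^\perp/F$, hence trivial there. It is therefore a transvection
\[
D\mapsto D+(D\cdot F)\,\mathsf v-\bigl(D\cdot\mathsf v+\tfrac12\mathsf v^2(D\cdot F)\bigr)F,
\]
for a rational class $\mathsf v$ orthogonal to all fibre components. The formula holds with $\beta=-\mathsf v^2$.

On the generic fibre $\mathsf v$ restricts to $\pm\psi(P)$. The expression of the N\'eron--Tate height as an intersection number \cite{Hri} gives $\beta=\langle\psi P,\psi P\rangle=k\langle P,P\rangle$, with heights now taken over $\C(t)$. Since $E$ is not constant, \eqref{eq:HS} gives $\beta\ge2c_0k$.
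\end{proof}

We next compare $\Phi$ with a conic bundle. Let $X\to\Pj^3$ be a smooth model on which $\Phi$ and $\rho$ are morphisms. Denote by $L_j$ the movable linear system of the hypersurfaces $H_j$. Then $L_0$ and $L_1$ are free on $X$, and both have degree $\gamma$ on $\Gamma$. Choose a general irreducible $\Q$-divisor $\Theta\sim_\Q\frac1\gamma(L_0+L_1)$ with small coefficient. The pair $(X,\Theta)$ is terminal, and $(K_X+\Theta)\cdot\Gamma=0$.

As in \cite{Cor}, run a minimal model program for $K_X+\Theta$ over $S$, and then one for the canonical class over $S$ with scaling of $\Theta$ (see \cite{KM}). Every step of the second program is $(K+\Theta)$-trivial, since $K+\lambda\Theta$ is negative on $\Gamma$ for $\lambda<1$. We obtain a Mori fibre space $\rho'\colon X'\to S'$, where $X'$ is terminal and $\Q$-factorial and $S'\to S$ is birational. Moreover:
\begin{itemize}
\item $K_{X'}+\Theta'\equiv\rho'^*A$ for a $\Q$-divisor $A$ on $S'$, where $\Theta'$ is the transform of $\Theta$;
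\item on a common resolution, $(K_X+\Theta)-(K_{X'}+\Theta')$ is effective.
\end{itemize}

Let $\Disc\subset S'$ be the discriminant curve of $\rho'$. Let $G_1,G_2\subset X'$ be two divisors, each the sum of a general member of $L_0$ and a general member of $L_1$. Define
\begin{equation}
\label{eq:Delta}
\Delta=\tfrac14\bigl(\Disc+\gamma^{-2}\rho'_*(G_1\cdot G_2)\bigr).
\end{equation}
This divisor is effective, and its nonzero coefficients are at least $1/(4\gamma^2)$.

We have $A\equiv K_{S'}+\Delta$; this is a form of Sarkisov's formula \cite{Sar}. Indeed, over a general very ample curve $Z\subset S'$ lies a smooth conic bundle surface. Its relative canonical class $K_{\mathrm{rel}}$ has square $-\Disc\cdot Z$. On this surface $\Theta'\equiv-K_{\mathrm{rel}}+((A-K_{S'})\cdot Z)\,\Gamma$, and squaring gives $(A-K_{S'})\cdot Z=\Delta\cdot Z$.

Let $\Lambda=\rho_*\ell$ be the class on $S$ of the image of a general line $\ell$, so that $F\cdot\Lambda=e$.

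\begin{lemma}
\label{lem:descent}
Let $0\le D\le\Delta$ be a $\Q$-divisor whose components dominate $\Pj^1$, and suppose that $\delta=D\cdot F\le1$. View $D$ on $S$, and put $q(j)=(\tau^j)^*D\cdot\Lambda$. Then $q$ is a polynomial in $j$ of degree at most two, with quadratic term $\frac12\beta\delta e\,j^2$. For $j\ge0$,
\[
0\le q(j)\le e+\frac{d_j+d_{j+1}}{\gamma}.
\]
\end{lemma}

\begin{proof}
The first assertion is Lemma \ref{lem:eichler}. The curves $\ell_j=\Phi^j(\ell)$ form a covering family, so effective divisors have non-negative degree on them. In particular $q(j)\ge0$.

At every point of $S$, the divisor $D$ has multiplicity at most $D\cdot F\le1$. So $(S,D)$ is canonical, and $K_{S'}+\Delta$ exceeds the pull-back of $K_S+D$ by an effective divisor. It follows that
\[
(K_S+D)\cdot\tau^j_*\Lambda\le(K_X+\Theta)\cdot\ell_j.
\]
On the left, $K_S\cdot\tau^j_*\Lambda\ge-e$. On the right, $\Theta\cdot\ell_j=(d_j+d_{j+1})/\gamma$.

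It remains to see that $K_X\cdot\ell_j\le0$. Take a smooth model dominating $X$ on which $\Phi^{-j}$ is a morphism to $\Pj^3$. There the canonical class has degree $-4$ on $\ell_j$, and it exceeds the pull-back of $K_X$.
\end{proof}

To use this lemma we need a lower bound for $\Delta\cdot F$. We work over $\overline{\K_1}$ with two models of $Y$.
\begin{itemize}
\item $Y'$ is the geometric generic fibre of $X'\to\Pj^1$. It is a smooth conic bundle over $F$.
\item $Y_0$ is the relatively minimal model of the fibration of $Y$ by the curves $C$. The map $\Phi$ is an automorphism of $Y_0$. Since $K_{Y_0}^2=0$ and $F$ has genus one, $Y_0$ is a $\Pj^1$-bundle over $F$.
\end{itemize}
On $Y_0$ we have
\begin{equation}
\label{eq:Y0}
C^2=\Gamma^2=K_{Y_0}\cdot C=0,\qquad C\cdot\Gamma=k,\qquad L_j\cdot C=N,\qquad L_j\cdot\Gamma=\gamma.
\end{equation}

\begin{lemma}
\label{lem:NF}
Let $s\in F$. Consider two $\Pj^1$-bundles over a neighbourhood of $s$, birational to each other over $F$. Suppose that a movable linear system of degree $\gamma$ on the fibres has, on both of them, multiplicity less than $\gamma/2$ at every point over $s$. Then the birational map is an isomorphism near $s$.
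\end{lemma}

\begin{proof}
Otherwise, factor the map into a shortest non-empty chain of elementary transformations over $s$. A transformation centred at a point of multiplicity $i<\gamma/2$ creates a point of multiplicity $\gamma-i>\gamma/2$. The next centre is a different point of the same fibre, so its multiplicity is at most $i$. By induction, the last bundle has a point of multiplicity greater than $\gamma/2$, a contradiction.
\end{proof}

\begin{lemma}
\label{lem:gain}
We have $k\,(\Delta\cdot F)\ge1/16$.
\end{lemma}

\begin{proof}
If $Y'$ has a singular fibre, then $\Delta\cdot F\ge1/4$ by \eqref{eq:Delta}. If $L_0$ or $L_1$ has a point of multiplicity at least $\gamma/2$ on $Y'$, then $G_1\cdot G_2\ge\gamma^2/4$ on $Y'$, and $\Delta\cdot F\ge1/16$.

In the remaining case, $Y'$ is a $\Pj^1$-bundle on which both systems have multiplicities less than $\gamma/2$. Since $\Phi$ carries $L_1$ to $L_0$, Lemma \ref{lem:NF} shows that $\Phi$ is an automorphism of $Y'$. The finite set of points of $F$ over which $Y'$ and $Y_0$ differ is then stable under $\tau$. As $\tau$ has no periodic points, $Y'=Y_0$.

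Now $K_{Y'}+\Theta'\equiv(\Delta\cdot F)\,\Gamma$. Intersect with $C$, and use \eqref{eq:Y0} and \eqref{eq:gammaN}. We get $k(\Delta\cdot F)=2N/\gamma>1/2$.
\end{proof}

We are ready to prove the bound for maps of type \textit{(B)}.

\begin{proposition}
\label{prop:caseB}
If $M=3$ and $\Phi$ is of type \textit{(B)}, then $N\le d^\kappa$ for an effectively computable absolute constant $\kappa$.
\end{proposition}

\begin{proof}
\emph{Step 1: bounds for $e$, $\gamma$ and $k$.}
Apply Lemma \ref{lem:descent} to the multiple of the non-vertical part of $\Delta$ with $\delta=\min\{1,\Delta\cdot F\}$. By Lemmas \ref{lem:eichler} and \ref{lem:gain}, $\beta\delta\ge c_0/8$. Also $\delta\ge1/(4\gamma^2)$.

Let $n_1$ be the least positive integer with $c_0n_1^2\ge32$, so that $\beta\delta n_1^2\ge4$. We have
\[
\beta\delta e\,n_1^2=q(0)-2q(n_1)+q(2n_1)\le2e+4d^{2n_1+1}/\gamma.
\]
The term $2e$ is at most half of the left-hand side. Hence $\beta\delta e\gamma n_1^2\le8d^{2n_1+1}$. Since $\beta\ge2c_0k$, we obtain
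\begin{equation}
\label{eq:step1}
e\gamma\le2d^{2n_1+1},\qquad k\le16\gamma^2d^{2n_1+1}/c_0.
\end{equation}

\smallskip\noindent\emph{Step 2: the points of $\Delta$ are close along orbits.}
Let $T\subset F(\overline{\K_1})$ be the finite set cut out by $\Delta$. Suppose that $s$ and $\tau^j(s)$ both lie in $T$, with $j\ge1$. They lie on components $T_1$ and $T_2=\tau^j(T_1)$ of $\Delta$. Put
\[
\epsilon=\min\{1/(4\gamma^2),\,1/(T_2\cdot F)\}.
\]
Lemma \ref{lem:descent} applies to both $\epsilon T_1$ and $\epsilon T_2$, with $\delta\ge1/(4\gamma^2)$.

For $D=\epsilon T_2$ we have $q(0)=\epsilon T_2\cdot\Lambda$ and $q(j)=\epsilon T_1\cdot\Lambda$. Both numbers are at most $e+1+d$. Since $q(\lfloor j/2\rfloor)\ge0$, we get
\[
\tfrac12\beta\delta e\cdot\tfrac14(j^2-1)\le e+1+d,
\qquad\text{so}\qquad
j^2\le1+16\gamma^2(d+2)/c_0.
\]
Let $n$ be the least positive integer which violates the last inequality.

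\smallskip\noindent\emph{Step 3: the base points of $L_0$ and $L_n$ are disjoint.}
Let $U\subset F$ be the finite set over which $L_0$ has base points on $Y_0$. The base points of $L_j$ on $Y_0$ lie over $\tau^{-j}(U)$.

Take $s\notin T$. By \eqref{eq:Delta}, $Y'$ is a $\Pj^1$-bundle near $s$, and both $L_0$ and $L_1$ are free there. If one of them is free over $s$ on $Y_0$, then $Y_0$ and $Y'$ agree near $s$ by Lemma \ref{lem:NF}, and so the other one is free too. Hence, for $s\notin T$,
\[
s\in U\iff\tau(s)\in U.
\]

Consider a $\tau$-orbit which meets $U$, and let $s_-$ and $s_+$ be its first and last points in $U$. The equivalence fails at $\tau^{-1}(s_-)$ and at $s_+$, so these two points lie in $T$. By Step 2 they are fewer than $n$ steps apart. Therefore $U\cap\tau^{-n}(U)=\emptyset$.

\smallskip\noindent\emph{Step 4: conclusion.}
We now compute intersection numbers on a model of $Y$ on which $L_0,\dots,L_n$ are free. By Step 3, $L_0\cdot L_n$ equals the corresponding number on $Y_0$. There, by \eqref{eq:Y0}, both systems have class $(\gamma C+N\Gamma)/k$. So
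\[
L_0\cdot L_n=2\gamma N/k.
\]

On the other hand, $L_j^2=e$ and $L_j\cdot L_{j+1}=L_0\cdot L_1\le de$. The differences $L_{j+1}-L_j$ lie in $\Gamma^\perp$, where the intersection form is negative semidefinite by the Hodge index theorem. The triangle inequality gives
\[
2(L_0\cdot L_n-e)=-(L_n-L_0)^2\le2n^2(d-1)e.
\]
Thus $N\le kn^2de/(2\gamma)$. By \eqref{eq:step1} and the choice of $n$, the right-hand side is at most an explicit power of $d$, because $d\ge2$.
\end{proof}

Propositions \ref{prop:caseA} and \ref{prop:caseB} prove part (1) of Theorem \ref{thm:main}.

\section{Construction of the invariants}
\label{sec:invariants}

Once the degree of the invariant curves is bounded, the invariants are found by linear algebra. The device is that of the Hirota--Kimura bases of Petrera, Pfadler and Suris \cite{PPS}. Theorem \ref{thm:main} tells us in which degree to look for them.

For $\Phi\in\Bir(\Pj^M)$ and $R\ge1$, let $m_1,m_2,\dots$ be the monomials of degree $R$. Consider the matrix of polynomials
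\[
\mathcal M_R(\mathbf x)=\bigl(m_i(\Phi^j(\mathbf x))\bigr)_{j,i},\qquad 0\le j\le R^2,
\]
where $\Phi^j(\mathbf x)$ is written with coprime entries. Let $\pi_R$ be the rational map which sends $\mathbf x$ to the kernel of $\mathcal M_R(\mathbf x)$, in Pl\"ucker coordinates.

\begin{proposition}
\label{prop:HK}
Let $\Phi$ be an elliptic translation with $N(\Phi)\le R$. Then the ratios of the coordinates of $\pi_R$ generate the field of invariants. They have degree at most $R\sum_{j=0}^{R^2}d_j$.
\end{proposition}

\begin{proof}
For general $\mathbf x$, the first $R^2+1$ points of the orbit are distinct points of the invariant curve through $\mathbf x$. By B\'ezout's theorem, a form of degree $R$ which vanishes at these points vanishes on the curve. So $\pi_R(\mathbf x)$ is the space of forms of degree $R$ vanishing on the curve.

These forms cut out the curve set-theoretically, as one sees by taking cones over it. Hence the general fibres of $\pi_R$ are exactly the invariant curves. The coordinates of $\pi_R$ are minors of $\mathcal M_R$, which gives the bound on the degree.
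\end{proof}

This leads to a finite criterion.

\begin{proposition}
\label{prop:test}
Let $\Phi\in\Bir(\Pj^3)$ have degree $d$, and let $R=\lceil d^\kappa\rceil$. Then $\Phi$ is an elliptic translation if and only if the following conditions hold:
\begin{enumerate}
\item[(i)] $\pi_R\circ\Phi=\pi_R$;
\item[(ii)] the general fibre of $\pi_R$ is an irreducible curve of geometric genus one;
\item[(iii)] $\Phi^j$ is not the identity for $1\le j\le12$.
\end{enumerate}
\end{proposition}

\begin{proof}
The conditions are necessary by Theorem \ref{thm:main} and Proposition \ref{prop:HK}.

Conversely, assume that they hold. We must show that $\Phi$ has infinite order. An automorphism of a curve of genus one which is not a translation has order at most six. So $\Phi$ is a translation on the generic fibre. If it had finite order $j>12$, we would get a rational map from $\Pj^3$ to the modular curve $X_1(j)$. This curve has positive genus, so the map would be constant, and the Jacobian of the generic fibre would be defined over $\C$. The first paragraph of the proof of Lemma \ref{lem:nonconstant} excludes this.
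\end{proof}

To treat maps which permute their invariant curves, we use a known $p$-adic argument.

\begin{lemma}
\label{lem:iterate}
Given $\Phi\in\Bir(\Pj^3)$ defined over a number field, one can compute $r\ge1$ such that every invariant of an iterate of $\Phi$ is an invariant of $\Phi^r$.
\end{lemma}

\begin{proof}
By Amerik \cite{Ame}, after a finite extension of the field, the reduction of $\Phi$ modulo some prime has a periodic point along whose orbit it is a local isomorphism. Such data can be found by exhaustive search. As in \cite{BGT}, they determine an explicit iterate $\Phi^r$ which preserves a $p$-adic ball and is congruent there to the identity modulo $p^2$. By Poonen \cite{Poo}, for $\mathbf x$ in this ball the sequence $\Phi^{rn}(\mathbf x)$ extends to an analytic function of $n\in\Z_p$.

The field of invariants of $\Phi^j$ is generated by functions defined over the number field. Let $f_1/f_2$ be one of them. The analytic function
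\[
n\longmapsto f_1(\Phi^{rn}\mathbf x)f_2(\mathbf x)-f_2(\Phi^{rn}\mathbf x)f_1(\mathbf x)
\]
vanishes at all positive multiples of $j$, so it vanishes identically. Take $n=1$. Since the ball is Zariski dense, $f_1/f_2$ is an invariant of $\Phi^r$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Part (1) follows from Theorem \ref{thm:main} and Proposition \ref{prop:HK}.

For part (2), recall that the birational maps of degree $d$ form a constructible set. Take an irreducible family of such maps. Over a dense open subset of the base, the degrees $d_j$ for $j\le R^2$ and the generic rank of $\mathcal M_R$ are constant, so $\pi_R$ varies algebraically. After shrinking this open set, each of the conditions (i), (ii) and (iii) holds either everywhere or nowhere on it. Noetherian induction concludes the proof.

For part (3), compute $r$ as in Lemma \ref{lem:iterate}. Some iterate of $\Phi$ is an elliptic translation if and only if $\Phi^r$ is one. This is decided by Proposition \ref{prop:test}, whose conditions are checked by elimination, factorisation and normalisation of curves. If the answer is positive, $\pi_R$ gives generators $I$ for the invariants of $\Phi^r$. The elementary symmetric functions of $I,I\circ\Phi,\dots,I\circ\Phi^{r-1}$ are invariants of $\Phi$. Each $I$ is algebraic over them, so two of them are independent.
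\end{proof}

\begin{remark}
Let $\Phi_h$ be the KHK discretisation, with step size $h$, of a quadratic vector field in dimension three. Suppose that $\Phi_h$ is an elliptic translation for infinitely many $h\in\C$. By Corollary \ref{cor:main}, it is then one for all but finitely many $h$. Applying Proposition \ref{prop:HK} over $\C(h)$, we see that its invariants can be chosen to depend rationally on $h$.
\end{remark}

\section{Conclusions}
\label{sec:concl}

We proved that an elliptic translation of $\Pj^3$ cannot have invariant curves of large degree unless its own degree is large. So the kind of integrability found in \cite{GG} for one finite family can be recognised, for any map of $\Pj^3$ with algebraic coefficients, by a computation that terminates. It also occurs in finitely many families in each degree. The two types were treated by different means: a pluricanonical form for type \textit{(A)}, and a conic bundle over a rational elliptic surface for type \textit{(B)}. Both arguments rest on the lower bound \eqref{eq:HS} for the height of the translation.

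Several questions are not answered here.
\begin{itemize}
\item Our constants are very large, mainly because $c_0$ is very small. The algorithm is therefore not practical as it stands, and we do not know the best exponent $\kappa$.
\item For $M\ge4$ we have no bound for maps of type \textit{(B)}. The surface $Y$ is replaced by a uniruled variety, which may carry many Mori fibre structures.
\item The algorithm does not cover maps with rational invariant curves. By Section \ref{sec:examples}, a bound for those must involve the coefficients of the map.
\item We do not treat maps with fewer than $M-1$ invariants. The first natural case is that of Liouville integrable maps whose level sets are abelian varieties of dimension at least two.
\end{itemize}

\end{document}
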